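\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem*{smallremark}{Remark}
\newtheorem{case}{Case}

\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cO{\mathcal{O}}
\def\wt{\widetilde}
\def\wh{\widehat}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
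\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The maximal number of cusps]{The maximal number of cusps of a plane curve\\ with given first Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an irreducible algebraic curve in $\C^2$ with first Betti number $b$ has at most $b+4$ cusps, and that this number is attained for every sufficiently large $b$. This gives the optimal linear estimate in a problem of Lin and Zaidenberg. For a cuspidal curve of genus $g$ in $\PP^2$ we replace Tono's bound $(21g+17)/2$ by $2g+15$, which is optimal up to the additive constant. The proofs rest on an inequality of Bogomolov--Miyaoka--Yau type for a log surface in which the curve has a small coefficient.
\end{abstract}

\maketitle

\section{Main result and discussion}

We study how the topology of an irreducible complex algebraic curve $C$ on a smooth surface limits the number of its singular points. We write $b=b_1(C)$ for the first Betti number and $\chi$ for the topological Euler characteristic.

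\begin{definition}
A singular point of $C$ is a \emph{cusp} if $C$ is locally analytically irreducible there. The curve is \emph{cuspidal} if all its singular points are cusps. A \emph{node} and an \emph{ordinary cusp} are the singularities $y^2=x^2$ and $y^2=x^3$. We denote by $s$, $c$ and $\nu$ the numbers of singular points, cusps and nodes of $C$. In particular, $c\leq s-\nu$.
\end{definition}

An irreducible curve $C\subset\C^2$ with $b=0$ has at most one singular point \cite{ZL}. Lin and Zaidenberg \cite{LZ} asked how $c$ is related to the topology of $C$ in general, and proposed the bound $c\leq 2b+1$. Borodzik and \.Zo\l\k{a}dek \cite{BZ} proved it for annuli. For curves with one place at infinity Borodzik \cite{Bor} obtained a bound with asymptotic slope $17/11$. For arbitrary irreducible curves Orevkov \cite{Ore}, extending an argument of Tono \cite{Tono}, proved that $c\leq\frac{21}{4}b+\frac{17}{2}$. In \cite[Remark 2]{Ore} he raised the issue of the optimal constants in such an estimate. He noted that the curves $y^2=p(x)^3$ have $c=b+1$, and that the only known curves with more cusps have $b\leq 7$. Our main result determines the optimal constants.

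\begin{theorem}\label{thm:affine}
\begin{enumerate}
\item Every irreducible curve $C\subset\C^2$ has at most $b+4$ singular points other than nodes. In particular, $$c\leq b+4.$$ Moreover, $s\leq b+5+2\sqrt{\nu}$.
\item For $b=35,36$ and for every $b\geq 1478$ there is an irreducible curve in $\C^2$ with first Betti number $b$ and with exactly $b+4$ singular points, all of which are ordinary cusps.
\end{enumerate}
\end{theorem}

The projective version of the problem has been studied mostly for cuspidal curves. Tono \cite{Tono} showed that a cuspidal curve of genus $g$ in $\PP^2$ has at most $(21g+17)/2$ cusps. For $g=0$ this was lowered to $6$ by Palka \cite{Pal} and to the sharp value $4$ by Koras and Palka \cite{KP}. For $g>0$ we know of no general improvement of Tono's bound.

\begin{theorem}\label{thm:projective}
Let $c(g)$ be the maximal number of cusps of a cuspidal curve of genus $g$ in $\PP^2$. Then
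$$2g+4\leq c(g)\leq\min\{2g+15,\ 3g+6\}.$$
In particular, $c(1)=9$. An elliptic cuspidal plane curve has nine cusps if and only if it is dual to a smooth cubic.
\end{theorem}

The upper bounds are special cases of a statement about arbitrary ambient surfaces. For a smooth connected surface $S$ put
$$\chi^*(S)=\begin{cases}\max\{\chi(S),1\}&\text{if $S$ is affine,}\\ \max\{\chi(S),3\}&\text{if $S$ is projective.}\end{cases}$$

\begin{theorem}\label{thm:general}
Let $C$ be a closed irreducible curve on a smooth affine or projective surface $S$. Then:
\begin{enumerate}
\item $s-\nu<6\chi^*(S)-\chi(C)$,
\item $s\leq 6\chi^*(S)-\chi(C)+2\sqrt{\nu\chi^*(S)}$,
\item $\frac13(s-\nu)+\frac14\nu\leq\chi^*(S)-\frac12\chi(C)$, and if equality holds then $C$ has only nodes and ordinary cusps.
\end{enumerate}
\end{theorem}

\begin{smallremark}
The order of magnitude of the term $\sqrt\nu$ cannot be improved, see Section \ref{ssec:nodes}. For $S=\C^2$ part (3) and the inequality $\nu\leq b$ give $s\leq(7b+6)/4$, hence $s\leq 2b+1$ also for small $b$. For Hirzebruch surfaces the theorem improves the bound $(21g+29)/2$ of Moe \cite{Moe}, see Corollary \ref{cor:Hirzebruch}.
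\end{smallremark}

The proof goes as follows. On a log resolution we give the proper transform of $C$ a small coefficient $\alpha$, we give all other boundary curves the coefficient $1$, and we run the log Minimal Model Program. If it ends with a fibration over a curve then the Hurwitz formula bounds the number of cusps. Otherwise an orbifold Euler number of the final surface is non-negative (Proposition \ref{prop:euler}). For $\alpha\leq\frac16$ each singular point other than a node lowers this number by at least $\alpha$, and each unit of $b$ raises it by $\alpha$. This explains the slope $1$. The main difficulty is that the program may merge singular points or make them smooth. In Section \ref{sec:weights} we introduce a system of weights which shows that nothing is lost in this process. The constant $4$ is obtained by taking $\alpha$ slightly larger than $\frac16$. The extremal curves come from the complex reflection group $G_{32}$.

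Several ingredients have close predecessors. Minimal models with a fractional boundary were applied to cuspidal curves by Palka \cite{Pal}. An Euler characteristic corrected by the number of connected components of the boundary is followed along a minimalization in \cite[\S4.1]{KPR}. Proposition \ref{prop:euler} is a variant of inequalities of Langer \cite{Lan} and, in the del Pezzo case, of Keel and McKernan \cite{KMc}. We prove it directly, using the orbibundle construction of Miyaoka \cite{Miy08}. Our local contributions are modelled on normalized volumes, whose relation to Langer's local Euler numbers is discussed in \cite{Li}. The estimates in Lemma \ref{lem:local} are the analogues of Langer's estimates for his numbers.

\tableofcontents

\section{Preliminaries}

\subsection{Log surfaces and vector bundles}\label{ssec:general}

For singularities of pairs and for the log Minimal Model Program we refer to \cite{KM} and \cite{Kol}. We use the standard abbreviations lc, klt, dlt and snc. A dlt surface has only quotient singularities. The same holds for an lc surface at the points of the support of its boundary.

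For a projective dlt surface $(Z,\Delta)$ one can successively contract irreducible curves $\Gamma$ with $\Gamma^2<0$ and $(K_Z+\Delta)\cdot\Gamma<0$. The pair remains dlt, and the process ends with a pair, denoted again by $(Z,\Delta)$, for which one of the following holds:
\begin{enumerate}
\item[(M1)] $K_Z+\Delta$ is nef,
\item[(M2)] $\rho(Z)=1$ and $-(K_Z+\Delta)$ is ample,
\item[(M3)] $Z$ has a $\PP^1$-fibration over a smooth curve, and $(K_Z+\Delta)\cdot F<0$ for a general fiber $F$.
\end{enumerate}

We need two theorems of Bogomolov. For the first see \cite{Bog}, and for the second \cite[Corollary 6.9]{EV}.

\begin{lemma}\label{lem:Bog}
Let $W$ be a smooth projective surface.
\begin{enumerate}[(i)]
\item Let $\cF$ be a rank two bundle on $W$ with Chern classes satisfying $c_1^2>4c_2$. Then there is a unique saturated invertible subsheaf $\cO(L)\subset\cF$ such that $(2L-c_1)^2\geq c_1^2-4c_2$ and $(2L-c_1)\cdot H>0$ for every ample $H$.
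\item If $D$ is a reduced snc divisor on $W$ then $\Omega^1_W(\log D)$ has no big invertible subsheaf.
\end{enumerate}
\end{lemma}

Let $\cG$ be a rank two bundle on $W$ which surjects onto an invertible sheaf $\mathcal Q$ on an effective divisor $A$. Then the kernel $\cG'$ is locally free and
\begin{equation}\label{eq:elm}
c_1(\cG')=c_1(\cG)-A,\qquad c_2(\cG')=c_2(\cG)-c_1(\cG)\cdot A+\deg\mathcal Q.
\end{equation}

\subsection{Adjunction}

Let $\Gamma$ be an irreducible curve on a projective surface $Z$ with quotient singularities and let $\wt\Gamma$ be its normalization. If $D$ is an effective $\Q$-divisor not containing $\Gamma$ then
\begin{equation}\label{eq:adj}
(K_Z+\Gamma+D)\cdot\Gamma=-\chi(\wt\Gamma)+\sum_{x\in\wt\Gamma}d_x,
\end{equation}
where $d_x\geq0$ are the coefficients of the different, see \cite[\S4.1]{Kol}.

\begin{lemma}\label{lem:adj}
Let $z\in Z$ be the image of $x\in\wt\Gamma$.
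\begin{enumerate}[(i)]
\item If $\Gamma$ is singular at $z$, or if $z$ lies on a component of $D$ with coefficient $1$, then $d_x\geq1$.
\item If $Z$ is singular at $z$ then $d_x\geq\frac12$. If in addition $z$ lies on a component of $D$ with coefficient $\alpha\leq1$ then $d_x\geq\frac12(1+\alpha)$.
\item If $Z$ is smooth at $z$ then $d_x\geq\mult_zD$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q\colon(\C^2,0)\to(Z,z)$ be the quotient by the local fundamental group $G$. Let $\Gamma'$ be a branch of $q^*\Gamma$ over the branch $x$ and let $n$ be the order of its stabilizer. The Hurwitz formula gives $d_x=1-(1-d')/n$, where
$$d'=2\delta(\Gamma')+\Gamma'\cdot(q^*\Gamma-\Gamma')+\Gamma'\cdot q^*D$$
and $\delta$ is the delta invariant. If $q^*\Gamma$ is singular then $d'\geq1$, so $d_x\geq1$. If it is smooth then $\Gamma$ is smooth at $z$ and $n=|G|$. All statements follow.
\end{proof}

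\subsection{Local contributions}

\begin{notation}\label{not:u}
We fix a rational number $\alpha$ such that
$$0<\alpha\leq\tfrac15\quad\text{or}\quad\alpha=\tfrac12.$$
Put $u=2\alpha$ in the first case and $u=\frac78$ in the second. For a singular point $p$ of a reduced curve on a smooth surface put
$$u_p=\begin{cases}2\alpha-\alpha^2&\text{if $p$ is a node,}\\ 2\alpha-\frac1{24}\max\{6\alpha-1,0\}^2&\text{if $p$ is an ordinary cusp,}\\ u&\text{otherwise.}\end{cases}$$
For $\alpha=\frac12$ these numbers are $\frac34$, $\frac56$ and $\frac78$. In all cases
\begin{equation}\label{eq:u}
\alpha\leq u_p\leq u\leq2\alpha,\qquad u<1,\qquad(1-\alpha)^2\leq2(1-u).
\end{equation}
\end{notation}

An \emph{$\alpha$-pair} is a projective dlt surface $(Z,\Delta)$ with $\Delta=B+\alpha E$, where $B$ and $E$ are reduced, possibly zero, and have no common components. It is klt outside $B$. A point $z\in Z\setminus B$ is \emph{special} if $Z$ or $E$ is singular at $z$. Other points of $Z\setminus B$ are \emph{ordinary}.

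\begin{definition}\label{def:e}
An \emph{extraction} over a special point $z$ is a projective birational morphism $\sigma\colon\wh Z\to Z$ from a normal surface which is an isomorphism over $Z\setminus\{z\}$, such that $F=\sigma^{-1}(z)_{\mathrm{red}}$ is a curve and the pair $(\wh Z,\sigma_*^{-1}\Delta+F)$ is lc. We associate with it the exceptional divisor
$$R_\sigma=K_{\wh Z}+\sigma_*^{-1}\Delta+F-\sigma^*(K_Z+\Delta)$$
and we put $e(z)=\inf_\sigma(-\frac14R_\sigma^2)$. For an ordinary point we put $e(z)=1-\alpha$ if $z\in E$ and $e(z)=1$ otherwise.
\end{definition}

Extractions are blowups of ideals supported at $z$, so they can be constructed on the analytic germ.

\begin{lemma}\label{lem:local}
Let $z$ be a special point of an $\alpha$-pair.
\begin{enumerate}[(i)]
\item Let $q\colon(\C^2,0)\to(Z,z)$ be the quotient by the local fundamental group $G$ and let $m=\mult_0q^*E$. Then $\alpha m<2$ and
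$$e(z)\leq\frac1{|G|}\Big(1-\frac{\alpha m}2\Big)^2\leq1.$$
\item If $Z$ is smooth at $z$ then $e(z)\leq1-u_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $D=\alpha q^*E$. The pair $(\C^2,D)$ is klt. Take a $G$-equivariant log resolution which starts with the blowup of the origin. For its exceptional curves $F_i$ let $a_i>0$ be the log discrepancies and let $m_i$ be the orders of the maximal ideal. Put $\gamma=\min a_i/m_i$. The first blowup gives $0<\gamma\leq2-\alpha m$.

Contract the curves with $a_i/m_i>\gamma$. We get an equivariant morphism $\tau\colon Y\to\C^2$ with a nonzero reduced exceptional divisor $F$. Let $\ell_1,\ell_2$ be general lines through the origin, and denote proper transforms on $Y$ by primes. The pair $(\C^2,D+\frac\gamma2(\ell_1+\ell_2))$ is lc, and its log pullback to $Y$ has boundary $F+D'+\frac\gamma2(\ell_1'+\ell_2')$. Hence $(Y,F+D')$ is lc, and $R_\tau=\gamma M$ with $M=\tau^*\ell_i-\ell_i'$. Since $0\leq\ell_1'\cdot\ell_2'=1+M^2$, we get $-R_\tau^2\leq\gamma^2$.

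The quotient $Y\to Y/G$ is ramified in codimension one only along $F$, which has coefficient $1$. So $\sigma\colon Y/G\to(Z,z)$ is an extraction and $R_\sigma^2=R_\tau^2/|G|$.

(ii) If $m\geq3$ then $e(z)\leq(1-\frac32\alpha)^2\leq1-u$ by (i). Otherwise $E$ has a local equation $y^2=x^n$ with $n\geq2$. Take a rational number $t=w_2/w_1\in[1,\frac n2]$, with $w_1,w_2$ coprime, and make the weighted blowup in which $x$ and $y$ have weights $w_1$ and $w_2$. Its exceptional curve $F$ has $F^2=-1/(w_1w_2)$ and log discrepancy $w_1+w_2-2\alpha w_2$.

If $t=\frac n2$, the proper transform of $E$ meets $F$ transversally in smooth points. If $t<\frac n2$, it meets $F$ only in the toric point of index $w_1$, where the different on $F$ has coefficient $1-(1-2\alpha)/w_1\leq1$. By inversion of adjunction \cite[Theorem 4.9]{Kol} the blowup is an extraction. Thus
$$e(z)\leq\frac{(1+t-2\alpha t)^2}{4t}.$$
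For a node take $t=1$. For an ordinary cusp and $\alpha>\frac16$ take $t=\frac32$. For $n\geq4$ and $\alpha=\frac12$ take $t=2$. In the remaining cases take $t=1/(1-2\alpha)$, which is at most $\frac n2$. Each time the right hand side equals $1-u_z$.
\end{proof}

\section{Basic inequality}

\subsection{Invariant curves}

Let $\omega\neq0$ be a rational $1$-form on a normal surface. We denote by $\dv\omega$ its divisor of zeros and poles. A curve is \emph{$\omega$-invariant} if it is tangent to the foliation defined by $\omega$.

\begin{lemma}\label{lem:notbig}
Let $(Z,D)$ be a projective lc surface with quotient singularities. If all components of $D$ are $\omega$-invariant then $\dv\omega+D$ is not big.
\end{lemma}

\begin{proof}
For a prime divisor $F$ on a smooth birational model of $Z$ let $o_F(\omega)$ be the order of $\omega$ along $F$ as a rational section of $\Omega^1(\log F)$. We claim that
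\begin{equation}\label{eq:order}
o_F(\omega)\geq\ord_F(\dv\omega+D),
\end{equation}
where the right hand side is the coefficient of $F$ in the pullback. Under a local quotient map $\C^2\to Z$ the assumptions are preserved, and both sides are multiplied by the ramification index over $F$. So we may work on a smooth germ. Multiplying $\omega$ by a function we may assume that $\dv\omega=0$. We use induction on the number of blowups needed to make the total transform of $\Supp D$ snc.

If $\Supp D=\{h=0\}$ is snc, with $h$ reduced, then invariance means that $\omega/h$ is a logarithmic form. Logarithmic forms pull back to logarithmic forms, so $o_F(\omega)\geq\ord_Fh\geq\ord_FD$.

Otherwise $\Supp D$ is singular at the origin, so $\omega$ vanishes there. Let $\beta$ be the blowup of the origin and $F_1$ its exceptional curve. The form $\beta^*\omega$ vanishes along $F_1$ to order at least $1$, and to order at least $2$ if $F_1$ is not invariant. We have $m=\mult_0D\leq2$. Put
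$$D'=\begin{cases}\beta_*^{-1}D+\max\{m-1,0\}F_1&\text{if $F_1$ is invariant,}\\ \beta_*^{-1}D&\text{otherwise.}\end{cases}$$
Then $\dv\beta^*\omega+D'\geq\beta^*D$, and all components of $D'$ are invariant. The new pair is lc. Indeed, for $m\geq1$ the divisor $D'$ is bounded by the log pullback of $D$, and for $m<1$ it has multiplicity less than $1$ at every point. Now \eqref{eq:order} follows by induction.

Let $f\colon X\to Z$ be a log resolution and let $D_X$ be the reduced divisor consisting of the proper transform of $D$ and all exceptional curves. By \eqref{eq:order} the saturated subsheaf of $\Omega^1_X(\log D_X)$ spanned by $\omega$ has divisor at least $f^*(\dv\omega+D)$. We conclude by Lemma \ref{lem:Bog}(ii).
\end{proof}

\subsection{The Euler number of a minimal pair}

For a constructible function $\varphi$ we write $\int\varphi\,d\chi=\sum_aa\,\chi(\varphi^{-1}(a))$.

\begin{proposition}\label{prop:euler}
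If an $\alpha$-pair $(Z,B+\alpha E)$ satisfies \textup{(M1)} or \textup{(M2)} then
$$\int_{Z\setminus B}e\,d\chi\geq0.$$
\end{proposition}

\begin{proof}
Let $Z^\circ$ be the set of ordinary points and put $\chi_\alpha=\chi(Z^\circ)-\alpha\chi(E\cap Z^\circ)$. Suppose that the integral is negative. Then there is a morphism $\sigma\colon\wh Z\to Z$, which is an extraction over every special point and an isomorphism elsewhere, such that
\begin{equation}\label{eq:neg}
\chi_\alpha-\tfrac14R^2<0.
\end{equation}
Here $R=K_{\wh Z}+\wh\Delta-\sigma^*(K_Z+\Delta)$, $\wh\Delta=\wh B+\alpha\sigma_*^{-1}E$, and $\wh B$ is the reduced divisor $\wh Z\setminus Z^\circ$.

Let $f\colon X\to\wh Z$ be a log resolution which is an isomorphism over $Z^\circ$. Let $B_X$ be the reduced divisor $X\setminus Z^\circ$ and $E_X$ the proper transform of $E$. Since $(\wh Z,\wh\Delta)$ is lc,
$$K_X+B_X+\alpha E_X=f^*(K_{\wh Z}+\wh\Delta)+N$$
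for an effective $f$-exceptional $\Q$-divisor $N$. By Kawamata's covering lemma \cite[\S3]{EV} there is a finite Galois covering $\pi\colon W\to X$, with $W$ smooth, such that $\alpha\pi^*E_X$ and $\pi^*N$ are integral. Let $n$ be its degree.

We construct a bundle on $W$ in two steps. First let $\cF_0$ be the kernel of the surjection
$$\pi^*\Omega^1_X(\log(B_X+E_X))\to\cO_{(1-\alpha)\pi^*E_X}$$
induced by the residue along $E_X$. It contains $\pi^*\Omega^1_X(\log B_X)$. By \eqref{eq:elm} we have $c_1(\cF_0)=\pi^*(K_X+B_X+\alpha E_X)$ and
$$c_2(\cF_0)=n\big(\chi(Z^\circ\setminus E)+(1-\alpha)\chi(E\cap Z^\circ)\big)=n\chi_\alpha.$$

Next, let $z$ be one of the finitely many points of $f(\Supp N)\subset\wh B$. Let $h$ be a local equation at $z$ of a Cartier multiple of $\wh B$. Near $f^{-1}(z)$ the form $\theta=f^*(dh/h)$ is logarithmic along $B_X$ and has a nonzero residue along each component of $B_X$. So $\pi^*\theta$ is a nowhere vanishing section of $\cF_0$ near the preimage of $z$. Exterior multiplication by these sections gives a surjection $\cF_0\to\det\cF_0|_{\pi^*N}$. Let $\cF$ be its kernel. By \eqref{eq:elm}
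$$c_1=c_1(\cF)=\pi^*f^*(K_{\wh Z}+\wh\Delta),\qquad c_2=c_2(\cF)=n\chi_\alpha.$$
The bundle $\cF$ is Galois equivariant, and by \eqref{eq:neg}
$$c_1^2-4c_2=n\big((K_Z+\Delta)^2+R^2-4\chi_\alpha\big)>n(K_Z+\Delta)^2\geq0.$$

Let $\cO(L)\subset\cF$ be as in Lemma \ref{lem:Bog}(i). Put $\psi=\sigma\circ f\circ\pi$ and $\xi=\frac1n\psi_*(2L-c_1)$. The class $2L-c_1-\psi^*\xi$ is orthogonal to all pullbacks from $Z$, so by the Hodge index theorem its square is not positive. Therefore,
$$\xi^2\geq\tfrac1n(2L-c_1)^2>(K_Z+\Delta)^2\geq0.$$
The class $2L-c_1$ lies in the positive cone, so $\xi$ has positive degree with respect to an ample divisor. Hence $\xi$ is big. We have $\frac2n\psi_*L=\xi+K_Z+\Delta$. In case (M1) this is a sum of a big and a nef divisor. In case (M2) we have $\xi\equiv-y(K_Z+\Delta)$ with $y>1$. In both cases $\psi_*L$ is big.

By uniqueness $\cO(L)$ is Galois invariant, so it is generically spanned by $\psi^*\omega$ for a rational $1$-form $\omega$ on $Z$. We take for $L$ the divisor of this rational section. Let $\{x=0\}$ be a prime divisor of $Z$ with coefficient $a\in[0,1]$ in $\Delta$. Over its general point $\cF$ is generated by $x^{-a}dx$ and $dy$. Write $\omega=x^k(P\,dx+Q\,dy)$, where $P$ and $Q$ are regular and not both divisible by $x$. The coefficient of this divisor in $\frac1n\psi_*L$ is $k+a$ if $x$ divides $Q$, and $k$ otherwise. Thus $\frac1n\psi_*L=\dv\omega+D$, where $D$ is the $\omega$-invariant part of $\Delta$. This contradicts Lemma \ref{lem:notbig}.
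\end{proof}

\section{Weights along the minimalization}\label{sec:weights}

In this section $S$ and $C$ are as in Theorem \ref{thm:general} and $\alpha$ is as in Notation \ref{not:u}. We prove the following inequality.

\begin{proposition}\label{prop:main}
$$\sum_{p\in\Sing C}(u_p-\alpha)\leq\chi^*(S)-\alpha\chi(C).$$
\end{proposition}

If $S$ is projective and $s\leq4$ then the left hand side is at most $4\alpha$ and the right hand side is at least $3-2\alpha$, so the inequality holds. From now on we assume that $s\geq5$ whenever $S$ is projective.

\subsection{Cells and their weights}

\begin{notation}
Let $V$ be a smooth projective completion of a log resolution of $(S,C)$ which is an isomorphism over $S\setminus\Sing C$. Let $E\subset V$ be the closure of $C\setminus\Sing C$ and let $D$ be the reduced divisor $V\setminus(S\setminus\Sing C)$. We choose $V$ so that $D+E$ is snc. In particular, $E$ is smooth.

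The connected components of $D$ are the curves $D_p$ over the points $p\in\Sing C$ and, if $S$ is affine, the boundary $D_\infty$. The latter is connected and supports an ample divisor on a suitable completion of $S$, so its intersection matrix is not negative definite.

We run the program of Section \ref{ssec:general} starting from the $\alpha$-pair $(V,D+\alpha E)$. A pair appearing in this process is denoted by $(Z,\Delta)$, with $\Delta=B+\alpha E$. Thus we keep the letter $E$ for the direct image, which is zero once $E$ has been contracted.

A \emph{cell} of $(Z,\Delta)$ is a connected component of $B$ or a point of $Z\setminus B$. If $S$ is affine, the image of $D_\infty$ lies in a connected component $M_\infty$ of $B$. All other cells are called \emph{finite}.
\end{notation}

Let $\Gamma$ be the curve contracted in one step of the program. If $\Gamma\subset B$ then the cells before and after the contraction correspond bijectively. If $\Gamma\not\subset B$ then the cells meeting $\Gamma$ merge into a single cell, and the other cells are unchanged.

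\begin{lemma}\label{lem:Gamma}
Assume that $\Gamma\not\subset B$. Let $d_x$ be the coefficients in \eqref{eq:adj} for the divisor obtained from $\Delta$ by omitting $\Gamma$. Then $\wt\Gamma\cong\PP^1$ and $\sum d_x<2$. Each cell contains the image of at most one point of $\wt\Gamma$.
\end{lemma}

\begin{proof}
Since $\Gamma^2<0$, raising the coefficient of $\Gamma$ in $\Delta$ to $1$ keeps $(K_Z+\Delta)\cdot\Gamma$ negative. So the first statement follows from \eqref{eq:adj}. If two points of $\wt\Gamma$ were mapped to one cell, each would have $d_x\geq1$ by Lemma \ref{lem:adj}(i).
\end{proof}

\begin{definition}\label{def:U}
We assign a \emph{weight} $U(M)$ to each cell $M$. On $V$ we put $U(D_p)=u_p$, $U(D_\infty)=1$, $U(z)=\alpha$ for $z\in E\setminus D$, and $U(z)=0$ for $z\notin D\cup E$. Cells which do not take part in a merging keep their weights. The cell $M$ created by the contraction of $\Gamma\not\subset B$ gets the weight
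\begin{align}
U(M)&=-1+\sum U(M')&&\text{if }\Gamma\neq E,\label{eq:merge}\\
U(M)&=-1+2\alpha+\sum(U(M')-\alpha)&&\text{if }\Gamma=E.\label{eq:mergeE}
\end{align}
The sums are taken over the cells $M'$ meeting $\Gamma$, and they have finitely many nonzero terms.
\end{definition}

By Lemma \ref{lem:Gamma} both formulas say that $1-U(M)=\int_{\wt\Gamma}(1-U)\,d\chi$. Therefore, the number
\begin{equation}\label{eq:Phi}
\Phi=\sum_{M\subset B}(1-U(M))+\int_{Z\setminus B}(1-U)\,d\chi
\end{equation}
is the same at all stages of the program. Computing it on $V$ we get
\begin{equation}\label{eq:PhiV}
\Phi=\chi(S)-\alpha\chi(C)-\sum_{p\in\Sing C}(u_p-\alpha).
\end{equation}

A cell is \emph{new} if it was created by a merging, at the present or at an earlier stage. Otherwise it is \emph{old}. Assume that $E$ has not been contracted. An old cell which is a point $z$ is of one of two kinds:
\begin{itemize}
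\item an ordinary point, over which $V\to Z$ is an isomorphism; then $U(z)=1-e(z)$;
\item the image of some $D_p$; then the germ $(Z,E,z)$ is isomorphic to $(S,C,p)$ and $U(z)=u_p$.
\end{itemize}
Let $r(M)$ be the number of points of the curve $E\subset V$ mapped to $M$. This number is additive under mergings. So \eqref{eq:u} and \eqref{eq:merge} give, by induction, for every finite cell
\begin{equation}\label{eq:r}
U(M)\leq u\,r(M)\ \text{ if $M$ is old},\qquad U(M)\leq u\,r(M)-1\ \text{ if $M$ is new}.
\end{equation}

\subsection{Bounds on the weights}

\begin{lemma}\label{lem:weights}
As long as $E$ has not been contracted, the following hold.
\begin{enumerate}[(i)]
\item $U(M)\leq u$ for every finite cell $M$, and $U(M_\infty)\leq1$.
\item $U(z)\leq\alpha\mult_zE$ for every smooth point $z$ of $Z$ outside $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
At each stage (ii) follows from (i). Indeed, if $\mult_zE\geq2$ we use $u\leq2\alpha$. If $z\notin E$ then $U(z)\leq0$ by \eqref{eq:r}. If $E$ is smooth at $z$ then either $z$ is old and $U(z)=\alpha$, or $z$ is new and $U(z)\leq u-1<0$.

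We prove (i) by induction. It holds on $V$. Consider the contraction of a curve $\Gamma\not\subset B+E$. Put
$$\mu=\sum\mult_zE,$$
where $z$ runs over the smooth points of $Z$ lying on $\Gamma\setminus B$. Call a cell meeting $\Gamma$ \emph{heavy} if it is a connected component of $B$ or a singular point of $Z$ lying on $E$. Let $j$ be the number of heavy cells. By (ii) and \eqref{eq:r} the other cells contribute at most $\alpha\mu$ to the sum in \eqref{eq:merge}. Hence it is enough to show that
\begin{equation}\label{eq:goal}
\alpha\mu<1,\qquad\text{and}\qquad(j-1)u+\alpha\mu\leq1\ \text{ if }j\geq2.
\end{equation}
Indeed, for $j=0$ the new weight is then negative. For $j\geq1$ it is at most the weight of any chosen heavy cell, provided that the remaining heavy cells are finite. We choose $M_\infty$ if it meets $\Gamma$.

Let $\Gamma'$ be the proper transform of $\Gamma$ on the minimal resolution $Z'$ of $Z$. Write the pullback of $K_Z$ as $K_{Z'}+\Theta$. Then $\Theta\geq0$, and an exceptional curve of self-intersection $-k$ has coefficient at least $1-\frac2k$ in $\Theta$. We have $\Gamma'^2<0$ and
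$$K_{Z'}\cdot\Gamma'+\Theta\cdot\Gamma'+\Delta\cdot\Gamma<0.$$
So $\Gamma'$ is a $(-1)$-curve and
$$\alpha\mu\leq\Delta\cdot\Gamma<1-\Theta\cdot\Gamma'\leq1.$$
This gives the first part of \eqref{eq:goal}. It also shows that $\Gamma$ can meet $B$ only in a singular point of $Z$.

Assume that $j\geq2$. Then $\Gamma$ passes through two singular points of $Z$, so $\Gamma'$ meets two disjoint exceptional curves. Together with $\Gamma'$ they span a negative definite lattice, so they are not both $(-2)$-curves. Hence $\Theta\cdot\Gamma'\geq\frac13$ and
\begin{equation}\label{eq:two}
\alpha\mu<\tfrac23.
\end{equation}
On the other hand, Lemmas \ref{lem:adj} and \ref{lem:Gamma} give
\begin{equation}\label{eq:diff}
\tfrac12j(1+\alpha)+\alpha\mu<2.
\end{equation}
In particular, $j\leq3$.

Let $j=2$. If $\alpha\leq\frac16$ then $u\leq\frac13$, so $u+\alpha\mu<1$ by \eqref{eq:two}. If $\frac16<\alpha\leq\frac15$ then \eqref{eq:two} gives $\mu\leq3$, so $u+\alpha\mu\leq5\alpha\leq1$. If $\alpha=\frac12$ then \eqref{eq:diff} gives $\mu=0$, and $u<1$.

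Let $j=3$. Then \eqref{eq:diff} reads $\alpha\mu<\frac12(1-3\alpha)$. So $\alpha\leq\frac15$ and $2u+\alpha\mu<\frac12(1+5\alpha)\leq1$. This proves \eqref{eq:goal}.
\end{proof}

\begin{lemma}\label{lem:afterE}
If $E$ has been contracted then $U(M)\leq0$ for every finite cell $M$, and $U(M_\infty)\leq1$.
\end{lemma}

\begin{proof}
These bounds are preserved by \eqref{eq:merge}, so it is enough to check them right after the contraction of $E$. Finite cells disjoint from $E$ have non-positive weights by \eqref{eq:r}. It remains to estimate the weight of the cell $M$ created by the contraction.

Call a cell meeting $E$ \emph{plain} if it is an ordinary point. By Lemma \ref{lem:weights}(ii) plain cells give non-positive terms in \eqref{eq:mergeE}. By Lemma \ref{lem:adj} every other cell meeting $E$ contributes at least $\frac12$ to the sum $\sum d_x<2$ of Lemma \ref{lem:Gamma}, and $M_\infty$ contributes at least $1$.

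If $S$ is affine then $E$ meets $M_\infty$ and at most one more cell which is not plain. So $M$ is the cell at infinity and
$$U(M)\leq-1+2\alpha+(1-\alpha)+(u-\alpha)=u<1.$$

Let $S$ be projective. At most three cells meeting $E$ are not plain. By Lemma \ref{lem:Gamma} all cells have $r\leq1$, so the images of the curves $D_p$ lie in distinct cells. Since $s\geq5$, at least two of these cells are plain. They are necessarily new, so by \eqref{eq:r} their weights are at most $u-1$. Thus
$$U(M)\leq-1+2\alpha+3(u-\alpha)+2(u-1-\alpha)=5u-3\alpha-3.$$
The last number equals $7\alpha-3<0$ for $\alpha\leq\frac15$, and $-\frac18$ for $\alpha=\frac12$.
\end{proof}

\begin{corollary}\label{cor:compare}
At every stage $\Phi\geq\int_{Z\setminus B}e\,d\chi$.
\end{corollary}

\begin{proof}
By Lemmas \ref{lem:weights} and \ref{lem:afterE} the first sum in \eqref{eq:Phi} is non-negative. The functions $e$ and $1-U$ agree on $Z\setminus B$ outside a finite set. So it is enough to show that $e(z)\leq1-U(z)$ for every $z\notin B$.

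Since $e\leq1$, we may assume that $U(z)>0$. Then $E$ has not been contracted. For old points the inequality follows from their description and from Lemma \ref{lem:local}(ii). Let $z$ be new. By \eqref{eq:r} we have $r(z)\geq2$, that is, $E$ has at least two branches at $z$. We also have $U(z)\leq u$.

If $Z$ is singular at $z$ then Lemma \ref{lem:local}(i) and \eqref{eq:u} give $e(z)\leq\frac12(1-\alpha)^2\leq1-u$. If $Z$ is smooth at $z$ and $z$ is not a node of $E$ then $e(z)\leq1-u$ by Lemma \ref{lem:local}(ii). If $z$ is a node then $U(z)\leq2u-1$ by \eqref{eq:r}, and $e(z)\leq(1-\alpha)^2\leq2-2u$ by \eqref{eq:u}.
\end{proof}

\subsection{The end of the program}

\begin{proof}[Proof of Proposition \ref{prop:main}]
If the final pair satisfies (M1) or (M2) then $\Phi\geq0$ by Proposition \ref{prop:euler} and Corollary \ref{cor:compare}. We conclude by \eqref{eq:PhiV}.

Assume it satisfies (M3). We get a $\PP^1$-fibration $V\to T$. Let $F$ be a general fiber and put $\ell=E\cdot F$. Then
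\begin{equation}\label{eq:fib}
D\cdot F+\alpha\ell<2.
\end{equation}
Let $\wt C$ be the normalization of $C$. We have $u_p-\alpha\leq\alpha$ and $\chi(C)\leq\chi(\wt C)-(s-c)$, so it is enough to prove that
\begin{equation}\label{eq:Hur}
\alpha(c+\chi(\wt C))\leq\chi^*(S).
\end{equation}
Note that if $\ell>0$ and $p$ is a cusp with $D_p$ vertical, then the fibration is a morphism on $S$ near $p$, so the point of $\wt C$ over $p$ is a ramification point of $\wt C\to T$.

\begin{case}
$S$ is affine.
\end{case}
Since $S$ contains no complete curves, \eqref{eq:fib} gives $D_\infty\cdot F=1$, $\alpha\ell<1$ and $D_p\cdot F=0$ for all $p$. We get a $\C^1$-fibration of $S$ onto an open subset $T^\circ\subset T$. Every fiber of such a fibration is set-theoretically a disjoint union of affine lines \cite[Chapter 3, \S1]{Miyanishi}, hence $\chi(S)\geq\chi(T^\circ)$. If $\ell=0$ then $C\cong\C^1$ and \eqref{eq:Hur} is clear. Otherwise the Hurwitz formula gives $c+\chi(\wt C)\leq\ell\chi(T^\circ)\leq\ell\chi^*(S)$, and \eqref{eq:Hur} follows.

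\begin{case}
$S$ is projective.
\end{case}
By \eqref{eq:fib} at most one of the curves $D_p$ is not vertical. Contracting the vertical ones we get a $\PP^1$-fibration of a smooth projective surface. The irreducible components of its fibers are smooth, so $\ell=0$ would imply $s\leq1$. Thus $\ell>0$, and the Hurwitz formula gives
$$c+\chi(\wt C)\leq D\cdot F+\ell\chi(T).$$
If $\chi(T)\leq0$ we are done, so let $T\cong\PP^1$. If $D\cdot F=1$ then $\alpha\ell<1$, and the left hand side of \eqref{eq:Hur} is less than $\alpha+2<3$. If $D\cdot F=0$ then it is at most $2\alpha\ell<4$. In this case $S$ itself is $\PP^1$-fibered over $\PP^1$, so $\chi(S)\geq4$.
\end{proof}

\section{The upper bounds}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Write $\chi^*=\chi^*(S)$ and let $\kappa$ be the number of ordinary cusps of $C$.

(1) Take $\alpha=\frac16+\varepsilon$ with a small rational $\varepsilon>0$. Then $u_p-\alpha$ is positive for a node, equals $\alpha-\frac32\varepsilon^2$ for an ordinary cusp, and equals $\alpha$ for all other singular points. Dividing the inequality of Proposition \ref{prop:main} by $\alpha$ we get
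$$s-\nu+\chi(C)\leq\frac{6\chi^*+9\kappa\varepsilon^2}{1+6\varepsilon}.$$
Since $\chi^*>0$, the right hand side is less than $6\chi^*$ for small $\varepsilon$.

(2) For rational $\alpha\in(0,\frac16]$ Proposition \ref{prop:main} reads
$$s+\chi(C)\leq\chi^*/\alpha+\alpha\nu.$$
By continuity this holds for all real $\alpha\in(0,\frac16]$. Take $1/\alpha=6+\sqrt{\nu/\chi^*}$.

(3) Take $\alpha=\frac12$. Then $u_p-\alpha$ equals $\frac14$ for a node, $\frac13$ for an ordinary cusp and $\frac38$ otherwise.
\end{proof}

For $S=\C^2$ we have $\chi^*=1$ and $\chi(C)=1-b$, which gives Theorem \ref{thm:affine}(1).

For $S=\PP^2$ we have $\chi^*=3$ and $\chi(C)=2-b$. So every irreducible projective plane curve satisfies
$$s-\nu\leq b+15\qquad\text{and}\qquad s\leq b+16+\sqrt{12\nu}.$$
If $C$ is cuspidal of genus $g$ then $b=2g$, and Theorem \ref{thm:general}(3) gives $c\leq3g+6$. This proves the upper bounds in Theorem \ref{thm:projective}.

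If $g=1$ and $c=9$ then equality holds in Theorem \ref{thm:general}(3), so all cusps are ordinary. Then $C$ has arithmetic genus $10$, so it is a sextic. By the Pl\"ucker formula its dual has degree $30-27=3$, and it has genus $1$, so it is a smooth cubic. Conversely, the dual of a smooth cubic is a cuspidal curve with nine cusps.

\begin{corollary}\label{cor:Hirzebruch}
A cuspidal curve of genus $g$ on a Hirzebruch surface $\F_n$ has at most $\min\{2g+21,3g+9\}$ cusps. A rational one has at most $8$ cusps.
\end{corollary}

\begin{proof}
The first statement is Theorem \ref{thm:general} with $\chi^*=4$. Suppose that $g=0$ and $c=9$. Then all cusps are ordinary, so $p_a(C)=9$. Let $\ell$ be the degree of $C$ over the base and let $k\geq0$ be its intersection number with the minimal section. The Hurwitz formula gives $\ell\geq6$, and for $n=0$ also $k\geq6$. Thus $p_a(C)=(\ell-1)(k-1+\frac12n\ell)\geq10$, which is a contradiction.
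\end{proof}

\begin{smallremark}
We do not know the sharp bound for rational cuspidal curves on Hirzebruch surfaces. It is at least $5$. Indeed, there is an irreducible plane sextic with singularities $A_8+A_4+3A_2+A_1$, see \cite[Table 1]{Deg}. Blowing up its node we get a rational cuspidal curve on $\F_1$ with five cusps.
\end{smallremark}

\section{Curves with many cusps}

\subsection{Affine curves with $b+4$ cusps}

The curves $y^2=p(x)^3$ are families of quadratic polynomials whose discriminant is a cube. We use quintic polynomials with the same property.

The Shephard group $G_{32}\subset GL(4,\C)$ is generated by reflections of order $3$. It has $40$ mirrors $\{\lambda_i=0\}$, and its basic invariants have degrees $12,18,24,30$. The associated Coxeter group is the symmetric group $S_5$. By a theorem of Orlik and Solomon \cite{OS}, a Shephard group and its Coxeter group have the same discriminant when written in suitable basic invariants. Hence there are basic invariants $f_2,\dots,f_5$ of $G_{32}$, with $\deg f_i=6i$, such that the polynomial
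$$P(v,y)=y^5+f_2(v)y^3+f_3(v)y^2+f_4(v)y+f_5(v)$$
satisfies
\begin{equation}\label{eq:disc}
\operatorname{disc}_yP(v,y)=\mathrm{const}\cdot\prod_{i=1}^{40}\lambda_i(v)^3,\qquad\mathrm{const}\neq0.
\end{equation}

Suppose that $v$ lies on exactly one mirror. Its stabilizer is then generated by one reflection, so near $v$ the quotient map $(f_2,\dots,f_5)$ has the form $(z_1^3,z_2,z_3,z_4)$. Thus $P(v,y)$ is a smooth point of the discriminant hypersurface in the space of quintics. This means that it has one double root and three simple roots.

\begin{proof}[Proof of Theorem \ref{thm:affine}(2)]
Fix integers $k\geq1$ and $0\leq m\leq k$. Let $\varphi\colon\C\to\C^4$ be general among polynomial maps with $\deg\varphi\leq k$ and $\deg(\lambda_1\circ\varphi)\leq m$. The polynomials $\lambda_i\circ\varphi$ have degrees $m,k,\dots,k$. Since we are free to add a general constant vector to $\varphi$, their product has $n=39k+m$ simple roots. Put
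$$C=\{(x,y)\in\C^2:P(\varphi(x),y)=0\}.$$
The projection $x\colon C\to\C$ is finite of degree $5$ and is \'etale outside these $n$ roots. Over each root there are three smooth points and one more point. Near the latter $C$ is given by a quadratic Weierstrass polynomial whose discriminant vanishes to order $3$, by \eqref{eq:disc}. This point is therefore an ordinary cusp. So $C$ has $n$ ordinary cusps, no other singular points, and $\chi(C)=5-n$.

We show that $C$ is irreducible. Let $y_1(x),\dots,y_5(x)$ be the roots of $P(\varphi(x),y)$ and let $v$ be the coefficient of $x^k$ in $\varphi$. As $x\to\infty$, the numbers $y_i/x^{6k}$ tend to the roots of $P(v,y)$. Since $v$ lies on at most one mirror, at least nine of the ten differences $y_i-y_j$ have order of growth $|x|^{6k}$. The product of all ten has order $|x|^{3n/2}$, and $3n/2>54k$. So all differences tend to infinity. If $P(\varphi(x),y)$ were a product of two monic polynomials in $y$ of positive degree, their resultant would be a non-constant polynomial in $x$. The corresponding curves would then meet, which is impossible, because $C$ is locally irreducible.

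Thus $b_1(C)=1-\chi(C)=n-4$. The numbers $n=39k+m$ include $39$, $40$ and all integers $n\geq39\cdot38=1482$.
\end{proof}

\subsection{Cuspidal projective curves with $2g+4$ cusps}

We prove the lower bound in Theorem \ref{thm:projective}. For $g=1$ it follows from the nine-cuspidal sextic. For other genera we use the curve $C_0\subset\C^2$ parametrized by
$$(t,y)=\big(w^2+\tfrac2w,\ w^4-4w\big),\qquad w\in\C^*.$$
In the coordinates $t$ and $\frac14(t^2-y)=2w+w^{-2}$ it is the affine part of the tricuspidal quartic. The projection $t\colon C_0\to\C$ is finite of degree $3$. Its critical points are the three ordinary cusps $w^3=1$. They are simple critical points and lie over the roots of $t^3=27$.

Let $k$ be odd, let $i\in\{1,3,5\}$ with $i\leq k$, and put $Q(x)=3+x^iR(x)$ for a general polynomial $R$ of degree $k-i$. Let $C\subset\PP^2$ be the closure of $\{(x,y):(Q(x),y)\in C_0\}$. It is birational to the curve $Q(x)=w^2+2/w$. The latter is a covering of degree $k$ of the $w$-line, totally ramified over $w=0$, so $C$ is irreducible.

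The polynomial $Q^3-27$ has the root $0$ of multiplicity $i$ and $3k-i$ simple roots. Over each of these roots $C$ has one singular point, of type $y^2=x^{3i}$ or $y^2=x^3$ respectively. There are no other singular points in $\C^2$.

The curve has two places at infinity. At the place over $w=0$ the function $x$ has a simple pole and $y$ vanishes. This is a smooth branch centered at $(1:0:0)$. Since $k$ is odd, there is one place over $w=\infty$, where $x$ and $y$ have poles of orders $2$ and $4k$. This is a branch of multiplicity $4k-2\geq2$ centered at $(0:1:0)$.

Thus $C$ is cuspidal and has $c=3k-i+2$ cusps. The function $x$ has degree $3$ on the normalization of $C$. It is ramified exactly at the points over the cusps, each time with index $2$. The Hurwitz formula gives $c=2g+4$. Finally, $g=\frac12(3k-i-2)$ takes every non-negative integer value except $1$. This completes the proof of Theorem \ref{thm:projective}.

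\subsection{The role of nodes}\label{ssec:nodes}

The dual of a general smooth plane curve of degree $d\geq4$ has degree $d(d-1)$ and genus $\frac12(d-1)(d-2)$. It has $3d(d-2)$ cusps and $\nu=\frac12d(d-2)(d^2-9)$ nodes. Hence $s-b=(2d+1)(d-2)$, which is asymptotic to $\sqrt{8\nu}$. After removing a general line we get a curve in $\C^2$ with $s-b=d^2-2d-1$, which is asymptotic to $\sqrt{2\nu}$. So a term of order $\sqrt\nu$ is necessary in Theorem \ref{thm:affine}(1) and in Theorem \ref{thm:general}(2).

\end{document}
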